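\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vn}{\vc{n}}
\newcommand{\vw}{\vc{w}}
\newcommand{\va}{\vc{a}}
\newcommand{\ve}{\vc{e}}
\newcommand{\vQ}{\vc{Q}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
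\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Ov}[1]{\overline{#1}}

\title{Onsager's exponent and the entropy production\\ in the Euler system of gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak solution of the Euler system of gas dynamics produces no entropy if it is H\"older continuous with an exponent larger than $1/3$. We show that, in 3--D, the entropy production can be prescribed at will below this threshold. For any $\alpha<1/3$, every bounded non--negative function of $(t,x)$ is the entropy production rate of a $C^\alpha$ solution conserving mass, momentum and energy. Moreover, arbitrarily $C^\alpha$--close to any smooth initial state, there is a single initial state from which \emph{all} small production rates are realized, each by infinitely many solutions. Finally, we determine, up to the endpoint, the regularity that characterizes the total entropy profiles of admissible $C^\alpha$ solutions: the critical H\"older exponent is $2\alpha/(1-\alpha)$.
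\end{abstract}

\section{Introduction}

In the classical picture of an inviscid gas, entropy is created in shock waves, at a rate determined by the Rankine--Hugoniot conditions. The theory of turbulence suggests a second mechanism, a cascade to small scales in a flow that remains continuous. We determine how regular such a flow can be, and which production rates it can have.

\subsection{Euler system}

The density $\vr$, the temperature $\vt$, and the velocity $\vv$ of a perfect gas satisfy
\begin{align}
\partial_t\vr+\Div(\vr\vv)&=0,\label{E1}\\
\partial_t(\vr\vv)+\Div(\vr\vv\otimes\vv)+\nabla p&=0,\label{E2}\\
\partial_t\Big(\frac12\vr|\vv|^2+c_vp\Big)+\Div\Big[\Big(\frac12\vr|\vv|^2+c_pp\Big)\vv\Big]&=0,\label{E3}
\end{align}
where $p=\vr\vt$, $c_v>0$ is an arbitrary constant, and $c_p=c_v+1$. We work in $I\times\Omega$, with $I=[0,T)$ and $\Omega=(\R/2\pi\Z)^3$. All solutions we construct are bounded, with $\vr$ and $\vt$ bounded away from zero. The \emph{entropy production rate} of a weak solution is the distribution
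\begin{equation}\label{entro}
\sigma=\partial_t(\vr s)+\Div(\vr s\vv),\qquad s=c_v\log\vt-\log\vr=c_v\log p-c_p\log\vr .
\end{equation}
The solution is \emph{entropy admissible} if $\sigma\ge0$. Its total entropy is $S(t)=\int_\Omega\vr s(t,\cdot)\,\D x$.

\subsection{Ill--posedness and Onsager's exponent}

Following De Lellis and Sz\'ekelyhidi \cite{DS10}, convex integration has produced many initial data with infinitely many entropy admissible solutions of \eqref{E1}--\eqref{E3}, see Feireisl et al.~\cite{FKKM}, Klingenberg et al.~\cite{KKMM}, and Chiodaroli and Feireisl \cite{CF}. These solutions are merely bounded. In the opposite direction, Drivas and Eyink \cite{DE} proved that $\sigma=0$ for solutions with Besov regularity above $1/3$, in particular for $C^\alpha$ solutions with $\alpha>1/3$. This is the rigid half of Onsager's conjecture for a gas. Shock waves show that $1/3$ is optimal in the $L^3$ scale, but they give no information on H\"older spaces.

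For incompressible fluids, the flexible half was proved by Isett \cite{Is18}, see also Buckmaster et al.~\cite{BDSV}. These results do not include the local energy inequality, which is the counterpart of $\sigma\geq 0$. With this inequality, H\"older continuous solutions were obtained by Isett \cite{Is22} and, for $\alpha<1/7$, by De Lellis and Kwon \cite{DK}. Giri, Kwon and Novack \cite{GKN} reached $1/3$ in the $L^3$ scale. For \emph{isentropic} compressible fluids, Giri and Kwon \cite{GK} constructed admissible solutions with $\alpha<1/7$. Very recently, Mao and Qu \cite{MQ} reached $\alpha<1/3$ for the isentropic system, without imposing the admissibility inequality.

We obtain the whole range $\alpha<1/3$ for the complete system, with the entropy inequality, and in fact with a given $\sigma$, see Theorems \ref{T1} and \ref{T2}.

\subsection{Entropy production rate as a selection criterion}

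An entropy admissible solution is called \emph{DiPerna admissible} \cite{DiP} if no other one with the same initial data has a total entropy that is nowhere smaller and somewhere larger. It is called \emph{Dafermos admissible} \cite{Daf} if no other one coincides with it up to some time and has a larger right derivative of $S$ at that time.

Our starting point is the work of Chiodaroli, Feireisl, Kreml and Markfelder \cite{CFKM}. They showed that Dafermos' criterion may reject the self--similar solution of a Riemann problem. They also asked which forms of the entropy production occur, and constructed, for $c_v=3/2$, bounded solutions with a given profile $S$. Their production rate has the form $\vr_0(x)\,\D h(t)\,\D x$, and the initial velocity is chosen after $h$. Abbatiello and Feireisl \cite{AF} obtained families of discontinuous solutions with common initial data and ordered entropy profiles.

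Theorem \ref{T1} shows that the entire space--time distribution of $\sigma$ acts as a free control parameter, at the highest possible H\"older regularity. The initial data are fixed first. Any small $\sigma$ can then be realized, and it can be changed at any moment without changing the past of the solution.

\subsection{Method}

We use an iteration of the type introduced in \cite{DS13}, with the estimates of material derivatives of \cite{Is17} and a flux defect as in \cite{Is22,DK,GK}. The known obstacle to reaching $1/3$ is the work done by the new stress defect on the new oscillations. It creates a flux defect that is too large, and it appears whenever a wave is switched on or off.

We avoid this by using the \emph{entropy waves} of the gas, meaning oscillations of the temperature at constant pressure. Each of our waves is born as a shear wave, turns into an entropy wave, and then passes its energy to the next shear wave. For this exchange there are an explicit stress and an explicit heat flux whose contributions to the entropy balance cancel \emph{pointwise} to leading order, see Section \ref{cell}.

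The waves act one after another, so they cancel the old defects only on average. Separating waves in time and correcting the difference by a linear problem is an idea of Cheskidov and Luo \cite{CL} and Giri and Radu \cite{GR}, used also in \cite{MQ}. We let the switching pattern travel through the gas at a small non--zero speed. It then resonates neither with the flow nor with sound, and the correction is local. Lower order terms are absorbed by a finite iteration in the spirit of K\"all\'en \cite{Kal}. Gevrey estimates remove the loss of derivatives.

\bigskip\hrule\bigskip

The main results are stated in Section \ref{M}. Section \ref{S} introduces subsolutions and the necessary calculus. One step of the iteration is carried out in Sections \ref{A} and \ref{W}, and the proof is completed in Section \ref{P}. Section \ref{C} contains concluding remarks.

\section{Solutions with given entropy production}\label{M}

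For $0<\gamma\le1$ and $\delta_0>0$, we introduce the family of measures on $I\times\Omega$
\[
\mathfrak S[\gamma,\delta_0]=\Big\{\sigma=\varsigma(t,x)\,\D h(t)\,\D x\ \Big|\ \varsigma\ \mbox{Borel},\ |\varsigma|\le1,\ h\ \mbox{non--decreasing},\ \|h\|_{C^\gamma(I)}\le\delta_0\Big\}.
\]
H\"older norms include the supremum norm. If $T<\infty$, this family contains a ball of $L^\infty(I\times\Omega)$.

\begin{Theorem}[\bf Solutions with given entropy production rate]\label{T1}
Let
\[
0<\alpha<\frac13,\qquad \frac{2\alpha}{1-\alpha}<\gamma\le1,\qquad 0<T\le\infty,\qquad\delta>0 .
\]
Let $(\Ov\vr,\Ov\vt,\Ov\vv)$ be a bounded Lipschitz solution of \eqref{E1}--\eqref{E3} in $[0,T+t_0)\times\Omega$ for some $t_0>0$, with $\inf\Ov\vr>0$ and $\inf\Ov\vt>0$.

Then there exist $\delta_0>0$ and initial data in $C^\alpha(\Omega)$ with the following property. For every $\sigma\in\mathfrak S[\gamma,\delta_0]$, the Euler system has infinitely many weak solutions with these initial data that satisfy \eqref{entro} and
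\[
\|(\vr,\vt,\vv)-(\Ov\vr,\Ov\vt,\Ov\vv)\|_{C^\alpha(I\times\Omega)}<\delta .
\]
One of them, denoted $U[\sigma]$, can be selected in such a way that $U[\sigma^1]=U[\sigma^2]$ in $[0,t]\times\Omega$ whenever $\sigma^1=\sigma^2$ in $[0,t]\times\Omega$.
\end{Theorem}

Any smooth initial state with positive density and temperature generates a suitable background solution for small $T$. For a constant background we may take $T=\infty$. We first derive two consequences.

\begin{Theorem}[\bf Onsager's exponent and entropy profiles]\label{T2}
Let $T<\infty$ and $0<\alpha<1/3$.
\begin{enumerate}[(i)]
\item Every non--negative $\sigma\in L^\infty(I\times\Omega)$ is the entropy production rate of a weak solution in $C^\alpha(I\times\Omega)$.
\item If $\widetilde S\in C^\gamma(I)$ is non--decreasing and $\frac{2\alpha}{1-\alpha}<\gamma\le1$, there is an entropy admissible solution in $C^\alpha(I\times\Omega)$ for which $S-\widetilde S$ is constant.
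\item Conversely, $S\in C^{\frac{2\alpha}{1-\alpha}}(I)$ for every weak solution in $C^\alpha(I\times\Omega)$ with $\inf\vr>0$, $\inf\vt>0$.
\end{enumerate}
\end{Theorem}

By \cite{DE}, statement (i) fails for every $\alpha>1/3$ and every $\sigma\neq0$.

\begin{proof}
Multiplying $\vr$ by a positive constant preserves \eqref{E1}--\eqref{E3} and multiplies $\sigma$ by the same constant. Thus (i) and (ii) follow from Theorem \ref{T1} with a constant background. In (ii) we take $\sigma=|\Omega|^{-1}\D\widetilde S\,\D x$.

Part (iii) is the argument of Isett \cite{Is13}; see \cite{DT} for its sharpness in the incompressible case. Write the system as $\partial_tV+\Div F(V)=0$, write $\vr s=\Sigma(V)$, and let $V_l$ be the mollification of $V$ in $x$ at scale $l$. For smooth $\Phi$ we have the commutator estimate $|\Phi(V)_l-\Phi(V_l)|\le Cl^{2\alpha}$, cf.~\cite{CET}. Hence $S_l=\int_\Omega\Sigma(V_l)\,\D x$ satisfies $|S-S_l|\le Cl^{2\alpha}$ and
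\[
|S_l'|=\Big|\int_\Omega\nabla\big[\Sigma'(V_l)\big]:\big(F(V)_l-F(V_l)\big)\,\D x\Big|\le Cl^{3\alpha-1}.
\]
To estimate $S(t)-S(t')$, take $l=|t-t'|^{1/(1-\alpha)}$.
\end{proof}

\begin{Corollary}[\bf Entropy rate admissibility]\label{C1}
Consider the initial data of Theorem \ref{T1}, with $\gamma<1$. Every value in $[0,\infty]$ equals $\frac{\D^+}{\D t}S(0)$ for infinitely many entropy admissible $C^\alpha$ solutions. In particular, no weak solution with these data and a finite initial rate is Dafermos admissible. Moreover, if $0\le\sigma\in\mathfrak S[\gamma,\delta_0/2]$, then $U[\sigma]$ is neither Dafermos nor DiPerna admissible.
\end{Corollary}

\begin{proof}
Take $\sigma=\D h\,\D x$ with $h=\min\{ct,c'\}$ or $h=c'\min\{t,1\}^\gamma$, where $c\ge0$ is arbitrary and $c'>0$ is small. For the last claim, choose a time $t_1$ at which the total entropy of $U[\sigma]$ has a finite derivative. Then compare $U[\sigma]$ with $U[\sigma+\D h\,\D x]$, where $h=c'\min\{(t-t_1)^+,1\}^\gamma$.
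\end{proof}

The rest of the paper contains the proof of Theorem \ref{T1}.

\section{Subsolutions}\label{S}

\subsection{Relaxed system}

We use the variables $U=(\vr,\vv,p)$, with $\vt=p/\vr$. A \emph{state} $\cU=(U;\sR,k,\vQ,\kappa,\bfphi)$ consists of $U$ and five \emph{defects}: a symmetric matrix $\sR$, scalars $k,\kappa$, and vectors $\vQ,\bfphi$. Its \emph{currents} $\cJ(\cU)=(\vr,\vm,\Pi,E,\vc F,\Sigma,\vc G)$ are
\begin{align*}
\vm&=\vr\vv,& E&=\tfrac12\vr|\vv|^2+c_vp+k,&\Sigma&=\vr s-\kappa,\\
\Pi&=\vr\vv\otimes\vv+p\Id+\sR,&\vc F&=(E+p)\vv+\sR\vv+\vQ,&\vc G&=\Sigma\vv+\vQ/\vt-\bfphi .
\end{align*}
Conversely, $\cU$ is an analytic function of $(p,\cJ)$. We set
\[
\fD\cJ=(\partial_t\vr+\Div\vm,\ \partial_t\vm+\Div\Pi,\ \partial_tE+\Div\vc F,\ \partial_t\Sigma+\Div\vc G).
\]
A smooth state is a \emph{subsolution with source} $\sigma$ if $\fD\cJ(\cU)=(0,0,0,\sigma)$. In the case $c_v=3/2$, and only then, we require in addition
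\begin{equation}\label{trace}
\tr\sR=2k,\quad\mbox{equivalently}\quad\tr\Pi=2E .
\end{equation}

Let $D=\partial_t+\vv\cdot\nabla$ and $Lg=\partial_tg+\Div(g\vv)$. The \emph{residuals} of a state are
\begin{align*}
r_0&=L\vr,\qquad r_1=\vr D\vv+\nabla p+\Div\sR,\qquad r_2=pDs+Lk+\sR:\nabla\vv+\Div\vQ,\\
r_3&=L\kappa+\frac{Lk+\sR:\nabla\vv}{\vt}+\frac{\vQ\cdot\nabla\vt}{\vt^2}+\Div\bfphi+\sigma,\\
r_4&=r_2+c_p\vt r_0=c_vDp+c_pp\Div\vv+Lk+\sR:\nabla\vv+\Div\vQ .
\end{align*}
Using $pDs=c_vDp-c_p\vt D\vr$, we find
\begin{equation}\label{res}
\fD\cJ(\cU)-(0,0,0,\sigma)=\Big(r_0,\ \ \vv r_0+r_1,\ \ \big(\tfrac12|\vv|^2+c_p\vt\big)r_0+\vv\cdot r_1+r_2,\ \ sr_0+\frac{r_2}{\vt}-r_3\Big).
\end{equation}

Suppose next that a state $\cU'$ depends on an additional periodic variable, and let $\av{\cdot}$ denote the mean in that variable. Let $U$ be independent of it, put $\vw=\vv'-\vv$, and assume $\av{\vr'}=\vr$, $\av{\vr'\vw}=0$. Expanding the currents in $\vw$ gives $\av{\cJ(\cU')}=\cJ(U;\Ov\sR,\Ov k,\Ov\vQ,\Ov\kappa,\Ov\bfphi)$, where
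\begin{equation}\label{aver}
\begin{aligned}
\Ov\sR&=\av{\sR'+\vr'\vw\otimes\vw+(p'-p)\Id},\qquad
\Ov k=\av{k'+\tfrac12\vr'|\vw|^2+c_v(p'-p)},\\
\Ov\vQ&=\av{\vQ'+\sR'\vw+k'\vw+\vr'\vw\big(\tfrac12|\vw|^2+c_p(\vt'-\vt)\big)},\\
\Ov\kappa&=\av{\kappa'+c_p\vr'\log\frac{\vr'}\vr-c_v\vr'\log\frac{p'}p},\\
\Ov\bfphi&=\av{\bfphi'+\vQ'\Big(\frac1\vt-\frac1{\vt'}\Big)+\frac{\sR'\vw+k'\vw}{\vt}+\kappa'\vw}\\
&\quad+\av{\vr'\vw\Big[\frac{|\vw|^2}{2\vt}+c_p\Big(\frac{\vt'}\vt-1-\log\frac{\vt'}\vt\Big)+\log\frac{p'}p\Big]}.
\end{aligned}
\end{equation}

\subsection{Gevrey estimates}

The word Gevrey means Gevrey of order $2$. All cut--off functions and mollifiers are taken in this class. A \emph{frame} is a finite family of vector fields. For a given frame, we write $f=O(a)$, \emph{with constant} $C$, if
\[
|X_1\cdots X_nf|\le a\,C^{n+1}(n!)^2\quad\mbox{for all $n\ge0$ and all $X_1,\dots,X_n$ in the frame.}
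\]
The constants never depend on the large parameter $\lambda$ introduced below, nor on the indices of waves and iterates. The frame formed by $\lambda^{-1}\partial_{x_i}$, $i=1,2,3$, and $\nu^{-1}D$ is denoted $[\lambda,\nu;\vv]$. We write $O_x(a)$ if the bound is required only for purely spatial derivatives.

\begin{Lemma}\label{LG}
\begin{enumerate}[(a)]
\item We have $O(a)O(a')=O(aa')$, and $XO(a)=O(a)$ for $X$ in the frame. Let $\Phi$ obey uniform Gevrey bounds on a convex set containing the ranges of $g$ and $g'$, and let $Xg,Xg'=O(1)$ for all $X$. Then $\Phi(g)=O(1)$, and $g-g'=O(a)$ implies $\Phi(g)-\Phi(g')=O(a)$.
\item The relation $f=O(a)$ persists in any frame whose fields are combinations of the given ones with $O(1)$ coefficients.
\item In the frame $[\lambda,\nu;\vv]$, let $Dg=\mathsf Bg+F$, where $\nabla\vv,\mathsf B=O(\nu)$ and $F=O(a\nu)$. If $g=O_x(a)$ at some time, then $g=O_x(a)$ during a subsequent time interval of length $C/\nu$. On any time interval where $g=O_x(a)$, we have $g=O(a)$.
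\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The first two claims follow from the Leibniz rule and $(n+1)^2\le4^n$. The chain rule expands $X_1\cdots X_n\Phi(g)$ as a sum over the partitions of the word into $m$ subwords, of lengths $n_1,\dots,n_m$. We have $m!\prod n_i!\le n!$, and the sum of $m!\prod n_i!$ over these partitions equals $n!\binom{n-1}{m-1}$. Hence $\Phi(g)=O(1)$. The last claim follows from the integral form of the mean value theorem.

(b) A word of length $n$ in the new fields expands into at most $C^n$ sums, each with the structure of $(c\,\partial)^nf$. A term with $n_0,\dots,n_n$ derivatives on its factors is bounded by $aC^{n+1}n!\prod n_i!$. The sum of $\prod n_i!$ over the terms is the value of $((1-\zeta)^{-1}\partial_\zeta)^n(1-\zeta)^{-1}$ at $\zeta=0$, which is at most $2^nn!$.

(c) By rescaling, let $\lambda=\nu=a=1$. For a spatial word $\partial^J$,
\begin{equation}\label{comm}
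D\partial^Jg=\partial^J(\mathsf Bg+F)-\sum_{\emptyset\ne J'\subset J}\partial^{J'}\vv\cdot\nabla\partial^{J\setminus J'}g .
\end{equation}
Suppose the derivatives of $g$ of order $i\le n=|J|$ are bounded by $K^{i+1}(i!)^2$, with $K$ large. Since $\binom ni((i-1)!\,(n-i+1)!)^2\le n(n!)^2$ for $1\le i\le n$, the right--hand side is at most $C'(n+1)K^{n+1}(n!)^2$, with $C'$ independent of $n$ and $K$. Integration along trajectories, Gronwall's comparison argument and induction on $n$ give the spatial bounds with $K=K_0e^{C't}$, where $t$ is the elapsed time.

Any other word of length $n+1$ has the form $X_1\cdots X_mD\partial^J$. We apply $X_1\cdots X_m$ to \eqref{comm}. Only words of length at most $n$ then act on $g$, and the same count gives the bound $C'(n+1)K^{n+1}(n!)^2\le K^{n+2}((n+1)!)^2$. This closes an induction on the length.
\end{proof}

From now on, $\lambda$ is large, $\ep$ is a fixed negative power of $\lambda$, and all scales lie between two fixed powers of $\lambda$. We call a quantity \emph{negligible}, and write $\approx0$, if it is $O(\lambda^{-K})$, where $K$ can be made as large as we wish by taking more terms in the truncated iterations below. Only finitely many operations occur in one step of the construction, and each loses a fixed power of $\lambda$. Thus $K$ and all truncation orders are finally fixed, independently of $\lambda$.

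\subsection{Oscillatory profiles}\label{prof}

Fix a \emph{slow frame} $[\lambda',\nu';\vv]$ and a frequency $N\ge\lambda'/\ep$. Let $Z_j\subset I\times\Omega$, $j\in\Z$, be a locally finite family of closed sets with $Z_i\cap Z_j=\emptyset$ for $|i-j|\ge2$. Let $\Psi_j$ be phases with values in $\R/2\pi\Z$, defined near $Z_j$, such that $\nabla\Psi_j=N\vn_j$, $\vn_j=O(1)$, and $D\Psi_j=O(N)$. We assume that $|\vn_j|$ is bounded below and that $\vn_j,\vn_{j+1}$ are uniformly linearly independent.

A \emph{profile} is a smooth function $G(t,x,y)$, $2\pi$--periodic in each $y_j$, which does not depend on $y_j$ when $(t,x)\notin Z_j$. Locally it depends on at most two of the $y_j$. We estimate profiles in the slow frame augmented by the fields $\partial_{y_j}$, and $\av G$ is the mean in $y$. A profile is \emph{evaluated} by setting $y_j=\Psi_j$. On profiles, $\partial_t$ and $\nabla$ denote total derivatives, for instance
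\[
\nabla=\nabla^{\rm slow}+N\sum_j\vn_j\partial_{y_j}.
\]
Total derivatives commute with each other, with $\av\cdot$, and with evaluation. Fourier multipliers in $y$ whose symbols are $O((1+|m|)^C)$, uniformly in the mode $m$, preserve $O(a)$, because they cost a fixed number of derivatives.

\begin{Lemma}\label{LA}
\begin{enumerate}[(a)]
\item If $G=O(a)$ is a scalar (vector) profile with $\av G=0$, there is a vector (symmetric traceless) profile $\cA G=O(a/N)$ with $\av{\cA G}=0$ and $\Div\cA G\approx G$.
\item Let $\cU'=O(1)$ be a state whose components are profiles, with $\vr',p'$ bounded below. Let $\cJ^0$ and $\sigma$ be independent of $y$, and suppose
\[
\fD\cJ(\cU')\approx(0,0,0,\sigma)=\fD\cJ^0,\qquad\av{\cJ(\cU')}\approx\cJ^0 .
\]
If $c_v=3/2$, let $\cJ(\cU')$ and $\cJ^0$ satisfy \eqref{trace}. Then, after a negligible change, the evaluation of $\cU'$ is a subsolution with source $\sigma$.
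\end{enumerate}
Both constructions are local in $(t,x)$.
\end{Lemma}

\begin{proof}
Write $\Delta=N^2(\Delta_y+\ep\mathcal B)$, where $\Delta_y$ has the symbol $-|\sum m_j\vn_j|^2$, and $\mathcal B$ preserves $O(a)$ and commutes with $\av\cdot$. On profiles of zero mean, let $\cG$ be a long partial sum of $N^{-2}\sum_{i\geq 0}(-\ep\Delta_y^{-1}\mathcal B)^i\Delta_y^{-1}$. Then $\cG G=O(aN^{-2})$ and $\Delta\cG G\approx G\approx\cG\Delta G$. As in \cite{DS13}, the matrix
\[
\mathsf T\vc g=\Delta(\nabla\vc g+\nabla\vc g^T)-\tfrac12\nabla^2\Div\vc g-\tfrac12\Delta\Div\vc g\ \Id
\]
is symmetric and traceless, and $\Div\mathsf T\vc g=\Delta^2\vc g$. For (a), take $\cA=\nabla\cG$ or $\cA=\mathsf T\cG^2$.

For (b), given $g=(g_0,\vc g_1,g_2,g_3)$, let $\mathfrak Bg$ be the currents
\[
\vr=E=\Sigma=0,\quad\vm=\nabla\Delta^2g_0,\quad\Pi=\mathsf T(\Delta\vc g_1-\partial_t\nabla g_0),\quad\vc F=\nabla\Delta^2g_2,\quad\vc G=\nabla\Delta^2g_3 .
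\]
Then $\fD\mathfrak B=\Delta^3$. Put $Y=\cG^3(\cJ(\cU')-\av{\cJ(\cU')})$ and $\cJ=\cJ^0+\Delta^3Y-\mathfrak B\fD Y$. We have $\fD\cJ=\fD\cJ^0$ exactly, and \eqref{trace} is preserved. Since $\Delta^3\fD Y=\fD\Delta^3Y\approx0$, also $\fD Y\approx\cG^3\Delta^3\fD Y\approx0$. Hence $\cJ\approx\cJ(\cU')$. The required state is the one determined by $(p',\cJ)$.
\end{proof}

\section{Convex integration ansatz}\label{A}

\subsection{The inductive step}

Fix $\beta\in(\alpha,1/3)$ with $2\beta<\gamma(1-\beta)$. For $z>1$ and $\iota>0$, we associate with $\lambda$ the scales
\begin{gather*}
u=\lambda^{-\beta},\quad\nu=u\lambda,\quad d=u^z,\quad\ep=\lambda^{-\iota},\quad\lambda_+=\lambda^z,\quad\lambda_-=\lambda^{1/z},\\
\Lambda=\lceil\ep^{-6}\lambda\rceil,\quad\mu=u\Lambda,\quad N=\lceil\ep\lambda_+\rceil,\quad\eta=\Lambda/N .
\end{gather*}
Scales with a subscript $\pm$ are those associated with $\lambda_\pm$; thus $u_+=d$. The new waves will have amplitude $d$ and frequency $N$. We fix first $z$ close to $1$, and then a small $\iota<\beta-\alpha$, so that for large $\lambda$
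\begin{equation}\label{par}
u\le\ep^3,\qquad d\le\ep^4u,\qquad d\le\eta\le\ep_+^4\Big(\frac{d_+}d\Big)^3,\qquad\frac{\nu\,\nu_-^{-\gamma}}{\lambda_-}+\frac1\lambda\le\ep^3d^3 .
\end{equation}
This is possible. Indeed, $\eta$ is comparable to $\lambda^{1-z+7\iota}$ and $(d_+/d)^3=\lambda^{-3\beta z(z-1)}$, so the third condition holds if $z-1<\beta z<1/3$ and $\iota$ is small. In the limit $z\to1$, $\iota\to0$, the last condition reduces to $\beta+\gamma(1-\beta)>3\beta$ and $1>3\beta$.

Let $\mathcal K\subset\{\vr>0,\ p>0\}$ be a compact convex set whose interior contains the closure of the range of the background solution $\Ov U$. We say that a subsolution is \emph{of level} $\lambda$ if, in the frame $[\lambda,\nu;\vv]$,
\begin{equation}\label{level}
\nabla U,\ DU=O(\nu),\qquad\sR,\ k,\ \vQ,\ \kappa=O(\ep^3d^2),\qquad\bfphi=O(\ep^3d^3).
\end{equation}

\begin{Proposition}[\bf Inductive step]\label{PI}
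For every $C_0$, the following holds for all large $\lambda$. Let $\cU$ be a subsolution of level $\lambda$ with source $\sigma=O(d^3\lambda)$, all with constant $C_0$, and let $U$ range in $\mathcal K$.

Then there is a subsolution $\cU_+$ with the same source, of level $\lambda_+$ with constant $1$, such that $|U_+-U|\le d/\ep$. For each $t>0$, its restriction to $[0,t]$ depends only on the restriction of $\cU$ to $[0,t]$. There is also a second such subsolution $\widetilde\cU_+$, equal to $\cU_+$ near $t=0$, with $\sup|\widetilde\vr_+-\vr_+|\ge\ep d$.
\end{Proposition}

In the remainder of this section we modify $\cU$ so that its defects become the moments of a chain of waves. The waves themselves are added in Section \ref{W}.

\subsection{A chain of waves}

Let $\vc f_j$, $j\in\Z$, be the $6$--periodic sequence
\[
(1,1,0),\ (1,-1,0),\ (0,1,1),\ (0,1,-1),\ (1,0,1),\ (-1,0,1).
\]
Any three consecutive terms are linearly independent. Hence the integer vectors $\ell_j=\vc f_j\times\vc f_{j+1}$ satisfy
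\[
\ve_j^0:=\frac{\ell_{j-1}\times\ell_j}{|\ell_{j-1}\times\ell_j|}=\pm\frac{\vc f_j}{\sqrt2}.
\]
The six matrices $\ve^0_j\otimes\ve^0_j$ form a basis of the symmetric matrices, and their sum is $2\Id$.

For small $\delta_1>0$, choose $W$ supported in $[-\delta_1,1+\delta_1]$ with $\sum_jW(h-j)^2=1$. Choose also a partition of unity $\psi_0,\dots,\psi_5$ on $\R$ such that
\[
\psi_0=1\ \mbox{on}\ (-\infty,3\delta_1],\qquad\psi_5=1\ \mbox{on}\ [1-3\delta_1,\infty),\qquad\psi_i=1\ \mbox{on}\ \big[\tfrac{i-1}4+4\delta_1,\tfrac i4-4\delta_1\big],\ 1\le i\le4 .
\]
Given angles $P=(P_{j,i})\in\R^{24}$, $6$--periodic in $j$, with $1\le i\le4$, we put $P_{j,0}=0$, $P_{j,5}=\pi/2$, and
\begin{gather*}
(\mathsf c_j,\mathsf s_j)(h,P)=W(h-j)\,(\cos,\sin)\Big(\sum_{i=0}^5\psi_i(h-j)P_{j,i}\Big),\\
\sM(h,P)=(\sM_1,\sM_2,\sM_3)=\sum_j\Big(\mathsf c_j^2\,\ve_j^0\otimes\ve_j^0,\ \ \mathsf c_j\mathsf s_j\,\ve^0_j,\ \ \mathsf c_j(\mathsf c_j^2+\mathsf s_j^2)\,\ve_j^0\Big).
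\end{gather*}
Here $\mathsf c_j$ and $\mathsf s_j$ are the shear part and the thermal part of the $j$--th wave, and $\sum_j(\mathsf c_j^2+\mathsf s_j^2)=1$. The position $h$ in the chain will be given by
\[
H(\hat t,y)=\hat t+M_0\sum_n\chi(\hat t-n)\sin y_n,
\]
where $\chi\ge0$ is supported in $[-2/3,2/3]$ and $\sum_n\chi(\cdot-n)=1$.

\begin{Lemma}\label{LP}
Let $\fa$ range in a compact subinterval of $(0,1/6)$. There are $\delta_1,\delta_2,M_0>0$ and a Gevrey function $P(\hat t,\fa,Y)$, $6$--periodic in $\hat t$ and defined for $Y\in\R^{3\times3}_{\rm sym}\times\R^3\times\R^3$, $|Y|\le\delta_2$, such that
\[
\av{\sM\big(H(\hat t,\cdot),P(\hat t,\fa,Y)\big)}=(\fa\Id,0,0)+Y .
\]
\end{Lemma}

\begin{proof}
The function $\sM$ is $6$--periodic in $h$. As $\delta_1\to0$, its mean over a period converges, with two derivatives in $P$, to
\[
\sM^\infty(P)=\frac1{24}\sum_{j=1}^6\sum_{i=1}^4\big(\cos^2P_{j,i}\ \ve_j^0\otimes\ve_j^0,\ \cos P_{j,i}\sin P_{j,i}\ \ve_j^0,\ \cos P_{j,i}\ \ve_j^0\big).
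\]
For an integer $m\ne0$, the quantity $|\langle e^{{\rm i}\pi mH/3}\rangle|$ is the product of the Bessel factors $|J_0(\pi mM_0\chi(\hat t-n)/3)|$. It tends to zero as $M_0\to\infty$, uniformly in $\hat t$, since one of the $\chi(\hat t-n)$ is at least $1/2$. Thus, taking $\delta_1$ small and then $M_0$ large, we make $\av{\sM(H,\cdot)}$ as close to $\sM^\infty$ in $C^2$ as we wish.

Define $\omega\in(\pi/4,\pi/2)$ by $\cos^2\omega=3\fa$, and let $P^0_{j,\cdot}=(\omega,-\omega,\pi-\omega,\pi+\omega)$. Then $\sM^\infty(P^0)=(\fa\Id,0,0)$. At these four angles, the derivatives of $(\cos^2,\cos\sin,\cos)$ are the four vectors $(\pm\sin2\omega,\cos2\omega,\pm\sin\omega)$, which span $\R^3$. Hence the differential of $\sM^\infty$ at $P^0$ is onto, and it has a right inverse $\mathsf B(\fa)$ analytic in $\fa$. The map
\[
Y'\mapsto\av{\sM(H,P^0+\mathsf BY')}-(\fa\Id,0,0)
\]
is therefore $C^1$--close to the identity on a small fixed ball, uniformly in $\hat t$ and $\fa$. We invert it by the contraction principle. The inverse is Gevrey in all variables, since the implicit function theorem holds in the Gevrey class, see Komatsu \cite{Kom}.
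\end{proof}

\subsection{Travelling modulation}

Put $\tau=(\ep^3\mu)^{-1}$ and take $[\ep^3\Lambda,\ep^3\mu;\vv]$ as the slow frame. Note that $\lambda\le\ep^6\Lambda$, $\nu\le\ep^6\mu$, and $\nu\tau\le\ep^3$. On the interval $I_j=\{t\in I:|t/\tau-j|\le M_0+3\}$, let $\xi_j[\ell]$ solve $D\xi=0$, with the value $\ell\cdot x$ at the left endpoint. Lemma \ref{LG}(c), applied to $\nabla\xi_j[\ell]-\ell$, gives $\nabla\xi_j[\ell]=\ell+O(\ep^3)$.

We use the profiles of Section \ref{prof}, with frequency $\Lambda$ and
\[
Z_n=\{|t/\tau-n|\le2/3\},\quad\Psi_n=\Lambda\xi_n[\ell_n']+\mu\omega_nt,\quad
(\ell'_n,\omega_n)=\begin{cases}((1,0,0),1)&n\ \mbox{odd},\\((0,1,0),\sqrt2)&n\ \mbox{even}.\end{cases}
\]
Set $\nabla_y=\sum\ell_n'\partial_{y_n}$ and $\partial_\omega=\sum\omega_n\partial_{y_n}$. Then
\begin{equation}\label{lead}
\Lambda^{-1}\nabla=\nabla_y+\ep^3(\cdots),\qquad\mu^{-1}D=\partial_\omega+\ep^3(\cdots),
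\end{equation}
where the dots stand for combinations of the frame fields with $O(1)$ coefficients. As $|m_1+\sqrt2m_2|\ge c/|m|$ for $m\in\Z^2\setminus\{0\}$, the operator $\partial_\omega^{-1}$ preserves $O(a)$ on profiles of zero mean.

\subsubsection{Target currents}

Let $c_0>0$ be a constant, and put
\[
c_1=\frac{2c_v-3}{2c_p}\,c_0,\qquad A_0=\Big(1-\frac{2c_1}p\Big)^{1/2},\qquad\fa=\frac{c_0}{pA_0^2}.
\]
We fix $c_0$ so small that $1/2\le A_0\le2$ and $\fa<1/6$ on $\mathcal K$, and we apply Lemma \ref{LP} to the range of $\fa$ on $\mathcal K$. Define
\[
\cJ^0=\cJ\big(U;\ \sR+c_1d^2\Id,\ k-c_1d^2,\ \vQ,\ \kappa+\tfrac12d^2\vr,\ \bfphi\big).
\]
Compared with $\cJ(\cU)$, the fields $\Pi$ and $E$ change by constants, $\vc F$ does not change, and $(\Sigma,\vc G)$ changes by a constant multiple of $(\vr,\vm)$. Hence $\fD\cJ^0=(0,0,0,\sigma)$. We also set
\[
p_1=-\frac{5c_0}{2c_p}d^2+\frac{2k-\tr\sR}{2c_v-3},\qquad\sR^\flat=\sR+(c_1d^2-p_1)\Id,
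\]
where the last fraction is omitted if $c_v=3/2$. Using \eqref{trace} in that case, we get
\begin{equation}\label{flat}
\sR^\flat=c_0d^2\Id+O(\ep^3d^2),\qquad\tfrac12\tr\sR^\flat+c_vp_1=k-c_1d^2 .
\end{equation}

\subsubsection{Unknowns}

The unknown $X$ consists of profiles $\hat\vr,\hat\vm,\hat p$ of zero mean, a profile $\hat A$, profiles $\hat\xi_j$ defined for $t\in I_j$, and a function $\hat Y(t,x)$. We put
\begin{gather*}
\vr^*=\vr+\frac{d^2}u\hat\vr,\qquad\vv^*=\vv+\frac{d^2}u\frac{\hat\vm}{\vr^*},\qquad p^*=p+p_1+d^2\hat p,\qquad A=d(A_0+\ep^2\hat A),\\
\xi_j=\xi_j[\ell_j]+\frac{\ep^3}\Lambda\hat\xi_j,\qquad\vn_j=\nabla\xi_j,\qquad\ve_j=\frac{\vn_{j-1}\times\vn_j}{|\vn_{j-1}\times\vn_j|},\qquad
\va_j=A\sqrt{\vt^*}\,\mathsf c_j\ve_j,\qquad b_j=\frac{A\,\mathsf s_j}{\sqrt{c_p}} .
\end{gather*}
Here $\mathsf c_j,\mathsf s_j$ are taken at $h=H(t/\tau,y)$ and $P=P(t/\tau,\fa,\ep\hat Y)$. From now on, $\vn_j$ always means $\nabla\xi_j$. The state $\cU^*$ is completed by the defects
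\begin{equation}\label{mom}
\begin{gathered}
\sR^*=\vr^*\sum_j\va_j\otimes\va_j,\qquad k^*=\tfrac12\tr\sR^*,\qquad\vQ^*=c_pp^*\sum_jb_j\va_j,\\
\kappa^*=\frac{c_p}2\vr^*\sum_jb_j^2,\qquad\bfphi^*=\frac38\vr^*\sum_j\Big(\frac{|\va_j|^2}{\vt^*}+c_pb_j^2\Big)\va_j .
\end{gathered}
\end{equation}

The symbol $\cN$ denotes any expression $\cN(X)$ with the following two properties, for large $\lambda$ and $X,X'=O(1)$: it is $O(1)$, and $X-X'=O(a)$ implies $\cN(X)-\cN(X')=O(a)$. By Lemma \ref{LG}, this class is closed under products, frame derivatives, Gevrey compositions, averaging, and the Fourier multipliers used here. For example, $\vn_j=\ell_j+\ep^3\cN$, $U^*-U=(d^2/u)\cN$, and
\begin{equation}\label{mom2}
\begin{gathered}
(\sR^*,\vQ^*,\bfphi^*)=\Big(pA^2\sM_1,\ \sqrt{c_p\vt}\,pA^2\sM_2,\ \tfrac38\vr\sqrt\vt A^3\sM_3\Big)+\ep^3(d^2\cN,d^2\cN,d^3\cN),\\
\kappa^*+k^*/\vt^*=\tfrac12\vr^*A^2 .
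\end{gathered}
\end{equation}
We impose three groups of equations and show that together they form a system $X=X_0+\ep\cN(X)$.

\subsubsection{Mean currents}

We require $\av{\cJ(\cU^*)}=\cJ^0$. Formulae \eqref{aver} apply with $\vw=(d^2/u)\cN=\ep^4d\,\cN$. In $\Ov\kappa+\Ov k/\vt$, the term linear in $\hat\vr$ has zero mean, and the terms linear in $p^*-p$ cancel. Thus
\[
\Ov\kappa+\Ov k/\vt=\tfrac12\vr\av{A^2}+\ep^3d^2\cN .
\]
The required value is $\frac12\vr d^2A_0^2+O(\ep^3d^2)$, so this equation reads
\begin{equation}\label{f1}
\langle\hat A\rangle=\ep\cN .
\end{equation}
The equations for $\Ov\sR$, $\Ov\vQ$, $\Ov\bfphi$ are
\[
\av{\sR^*}=\sR^\flat+\ep^3d^2\cN,\qquad\av{\vQ^*}=\vQ+\ep^3d^2\cN,\qquad\av{\bfphi^*}=\bfphi+\ep^3d^3\cN .
\]
By \eqref{level}, \eqref{flat} and \eqref{mom2}, they have the form $\av\sM=(\fa\Id,0,0)+\ep^2\cN$. By Lemma \ref{LP}, this is
\begin{equation}\label{f2}
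\hat Y=\ep\cN .
\end{equation}
The remaining equation, for $\Ov k$, is one half of the trace of the equation for $\Ov\sR$, by \eqref{flat}.

\subsubsection{Oscillatory part of the field equations}

We require that the residuals $r_1^*,\dots,r_4^*$ of $\cU^*$ be independent of $y$. Since $d^2\Lambda/u\le\ep^8\mu$ and $d^2\nu/u\le\ep^6d^2\Lambda$, we have
\[
\nabla U^*,\ D^*U^*=\ep^6\mu\cN,\qquad(D^*-D)\cN=\ep^8\mu\cN,\qquad(D^*-D)U,\ \ (U^*-U)\otimes DU=\ep^6d^2\Lambda\cN .
\]
The terms $L^*k^*$, $\sR^*:\nabla\vv^*$ and $D^*(p^*-p)$ are $d^2\mu\cN$, hence $\ep^3d^2\Lambda\cN$. We subtract from $r_1^*,r_2^*,r_4^*$ the corresponding residuals of $\cU$, which vanish, and use \eqref{level} and \eqref{lead}. With $\sM^0$ denoting the value of $\sM$ for $\hat Y=0$, we obtain
\begin{align*}
r_1^*&=d^2\Lambda\big(\partial_\omega\hat\vm+\nabla_y\hat p+pA_0^2\Div_y\sM_1^0+\ep\cN\big),\\
r_2^*&=d^2\Lambda\big(-c_p\vt\,\partial_\omega\hat\vr+\sqrt{c_p\vt}\,pA_0^2\Div_y\sM_2^0+\ep\cN\big),\\
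r_4^*&=u^{-1}d^2\Lambda\big(c_p\vt\Div_y\hat\vm+\ep\cN\big).
\end{align*}
In $r_3^*$, we have $L^*\kappa^*+L^*k^*/\vt^*=L^*(\frac12\vr^*A^2)+k^*D^*\vt^*/(\vt^*)^2$ by \eqref{mom2}. Apart from $\vr^*AD^*A$, each term of $r_3^*$ either contains a derivative of $U^*$, or is one of $\Div\bfphi^*$ and $\sigma$, which are $d^3\Lambda\cN=\ep^4d^2\mu\cN$. Therefore
\[
r_3^*=\ep^2d^2\mu\big(\vr A_0\,\partial_\omega\hat A+\ep\cN\big).
\]
We now take the parts of zero mean. The equations for $r_2^*$ and $r_3^*$ are solved for $\hat\vr$ and $\hat A-\langle\hat A\rangle$ by $\partial_\omega^{-1}$. The equation for $r_4^*$ gives $\Div_y\hat\vm$. Applying $\Div_y$ to the equation for $r_1^*$ then gives $\hat p$, and $\partial_\omega^{-1}$ gives $\hat\vm$. The resulting equivalent system is
\begin{equation}\label{f3}
(\hat\vr,\hat\vm,\hat p,\hat A-\langle\hat A\rangle)=\mbox{a given $O(1)$ profile}+\ep\cN .
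\end{equation}

\subsubsection{Transport of the phases}

We require $D^*\xi_j=0$. Since $D^*\xi_j=\ep^3\Lambda^{-1}D\hat\xi_j+(d^2/u)\cN$, this means $D\hat\xi_j=\ep^5\mu\cN$. The part of zero mean is $\partial_\omega\hat\xi_j=\ep^3\cN$. The mean part is $D\langle\hat\xi_j\rangle=\ep^2\tau^{-1}\cN$, which we solve with zero data at the left endpoint of $I_j$. By Lemma \ref{LG}(c),
\begin{equation}\label{f4}
\hat\xi_j=\ep\cN .
\end{equation}

\subsubsection{The modulated subsolution}

Equations \eqref{f1}--\eqref{f4} have the announced form $X=X_0+\ep\cN(X)$. The iterates $X_{i+1}=X_0+\ep\cN(X_i)$ satisfy $X_i=O(1)$ and $X_{i+1}-X_i=O(\ep^{i+1})$ for each fixed $i$. After a fixed number of steps, all three groups of equations hold up to negligible errors.

The right--hand side of \eqref{res} equals $\mathsf L(U)(r_1,\dots,r_4)$, with an invertible matrix $\mathsf L(U)$ analytic in $U$. For $\cU^*$, its mean is $\fD(\av{\cJ(\cU^*)}-\cJ^0)\approx0$. As $r_i^*\approx\av{r_i^*}$ and $\av{\mathsf L(U^*)}=\mathsf L(U)+O(\ep)$, all the residuals are negligible. We apply Lemma \ref{LA}(b) and evaluate all profiles, including $H$.

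We obtain a subsolution $\cU^*$ with source $\sigma$ and $|U^*-U|\le d$. By Lemma \ref{LG}(b), in the frame $[\Lambda,\mu;\vv^*]$ the relations \eqref{mom} hold up to negligible errors, the frame derivatives of $H$ are $O(1)$, and
\begin{equation}\label{out}
\nabla U^*,\ D^*U^*=O(\mu),\quad\va_j,\ b_j=O(d),\quad\vn_j=\ell_j+O(\ep^3),\quad D^*\xi_j\approx0,\quad\sigma=O(d^3\Lambda).
\end{equation}

\section{Convex integration}\label{W}

We complete the proof of Proposition \ref{PI}. In this section we drop the asterisks, so $\cU$ is the modulated subsolution. We use new profiles, with the slow frame $[\Lambda,\mu;\vv]$ and
\[
\Psi_j=N\xi_j,\qquad Z_j=\{j-3\delta_1\le H\le j+1+3\delta_1\}.
\]
Since $|H-t/\tau|\le M_0$, the functions $\xi_{j-1},\xi_j,\xi_{j+1}$ are defined near $Z_j$. The amplitudes $\va_j,b_j$ are supported in $\{j-\delta_1\le H\le j+1+\delta_1\}$. The choice of $P_{j,0}$, $P_{j,5}$ and $\ve_j$ gives
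\begin{equation}\label{supp}
\mbox{only $b_j$ and $\va_{j+1}$ can be non--zero on }Z_j\cap Z_{j+1};\qquad\va_i\cdot\vn_j=0\ \mbox{on $Z_j$ for all $i$.}
\end{equation}
As $d_+/d\le d/u$, conditions \eqref{par} imply the following inequalities, which we use repeatedly:
\[
d\le\eta\le\ep,\qquad u^2\eta\le d^2,\qquad\eta\mu\le d\Lambda\le\mu\le dN .
\]

\subsection{Equation of continuity}

Let $f(y)=\cos y+\cos2y$, so that $\av f=0$, $\av{f^2}=1$, and $\av{f^3}=3/4$. We write $f_j=f(y_j)$, and similarly for other functions of one variable. With $B=\sum_jb_jf_j$, define
\begin{gather*}
\vr_+=\vr(1-B),\qquad p_+=p,\qquad\vv_+=\vv+\vw,\\
\vr_+\vw=\vr\sum_j\va_jf_j-\cA\Big(\Div\Big(\vr\sum_j\va_jf_j\Big)-L(\vr B)\Big).
\end{gather*}
The argument of $\cA$ has zero mean. It is $O(d\Lambda)$, because $\va_j\cdot\vn_j=0$ and $D\xi_j\approx0$. Hence
\[
\av{\vr_+}=\vr,\qquad\av{\vr_+\vw}=0,\qquad r_0^+\approx0,\qquad\vt_+=\frac\vt{1-B},\qquad\vw=\sum_j\va_jf_j+O(d\eta),
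\]
and
\begin{equation}\label{grad}
\nabla\vv_+=N\sum_jf_j'\,\va_j\otimes\vn_j+O(\mu),\qquad\nabla\vt_+=N\vt\sum_jf_j'\,b_j\vn_j+O(\mu).
\end{equation}

By \eqref{supp}, $N\vw\cdot\vn_j=O(d\Lambda)$ on $Z_j$. Thus, on profiles, $D_+=D+\vw\cdot\nabla$ is the slow part of $D$ plus a combination of frame fields with $O(d\Lambda)$ coefficients. The equations $r_1=r_2=0$ show that $\vr D\vv+\nabla p$ and $pDs$ are $O(d^2\Lambda)$. Since $s_+=s-c_p\log(1-B)$, we find
\begin{equation}\label{forc}
\begin{aligned}
\vr_+D_+\vv_++\nabla p&=\sum_j\vc V_jf_j+O(d^2\Lambda),&\vc V_j&=\vr\big(D\va_j+\va_j\cdot\nabla\vv-b_jD\vv\big)=O(d\mu),\\
pD_+s_+&=\sum_j\Theta_jf_j+O(d^2\Lambda),&\Theta_j&=p\big(c_pDb_j+\va_j\cdot\nabla s\big)=O(d\mu).
\end{aligned}
\end{equation}

\subsection{Exchange between entropy waves and shear waves}\label{cell}

We compensate the sums in \eqref{forc} by a stress $\sR^\circ$ and a heat flux $\vQ^\circ$. A generic choice would contribute $O(d^2\mu)$ to $r_3^+$, whereas we can afford only $O(d^3\Lambda)$.

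Let $g$ be the odd primitive of $f$, and let $\varpi=-gf'$. The function $\varpi$ is even and has mean $1$. Let $\tilde g$ be the odd primitive of $\varpi-1$. Choose $\zeta_j=\zeta(H-j-1)$, where $\zeta=1$ on $[-2\delta_1,2\delta_1]$ and $\zeta$ is supported in $(-3\delta_1,3\delta_1)$. Let $(\vn_j^\sharp,\vn_{j+1}^\flat)$ be the basis of the plane $\ve_{j+1}^\perp$ dual to $(\vn_j,\vn_{j+1})$. Put
\[
\mathsf S_j=\vc V_j\otimes\vn_j^\sharp+\vn_j^\sharp\otimes\vc V_j-(\vc V_j\cdot\vn_j)\,\vn_j^\sharp\otimes\vn_j^\sharp-t_j\,\ve_{j+1}\otimes\ve_{j+1},
\]
with the scalar $t_j$ chosen so that $\tr\mathsf S_j=0$. Then
\begin{equation}\label{Sj}
\mathsf S_j\vn_j=\vc V_j,\qquad\ve_{j+1}\cdot\mathsf S_j\vn_{j+1}=0 .
\end{equation}
The vector fields
\[
\vc X_j=g_{j+1}(\varpi_j-1)\,\vn_{j+1}^\flat-f_{j+1}\tilde g_j\,\vn_j^\sharp,\qquad
\vc Y_j=g_j(\varpi_{j+1}-1)\,\vn_j^\sharp-f_j\tilde g_{j+1}\,\vn_{j+1}^\flat
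\]
are orthogonal to $\ve_{j+1}$, and they are annihilated by the fast divergence $\sum_i\vn_i\cdot\partial_{y_i}$. We define
\begin{align*}
\sR^\circ&=-\frac1N\sum_j\Big[g_j\mathsf S_j+\zeta_j(\ve_{j+1}\cdot\vc V_{j+1})\big(\ve_{j+1}\otimes\vc X_j+\vc X_j\otimes\ve_{j+1}\big)\Big],\\
\vQ^\circ&=-\frac1N\sum_j\Theta_j\big[g_j\vn_j^\flat+\zeta_j\vc Y_j\big].
\end{align*}
Both profiles are $O(du\eta)$ and odd under $y\mapsto-y$, and $\sR^\circ$ is traceless. Moreover,
\begin{equation}\label{divs}
\Div\sR^\circ=-\sum_j\vc V_jf_j+O(d^2\Lambda),\qquad\Div\vQ^\circ=-\sum_j\Theta_jf_j+O(d^2\Lambda).
\end{equation}

We contract them with the leading terms of \eqref{grad}. The terms $g_j\mathsf S_j$ and $g_j\vn_j^\flat$ interact only with the $j$--th wave, by \eqref{supp}, \eqref{Sj} and $\vn_j^\flat\cdot\vn_{j-1}=0$. They contribute $\varpi_j\,\va_j\cdot\vc V_j$ and $\varpi_j\vt b_j\Theta_j$, respectively. On the support of $\zeta_j$, only $\va_{j+1}$ and $b_j$ are present. There the terms with $\vc X_j$ and $\vc Y_j$ contribute $\zeta_j\varpi_{j+1}(\varpi_j-1)\,\va_{j+1}\cdot\vc V_{j+1}$ and $\zeta_j\varpi_j(\varpi_{j+1}-1)\vt b_j\Theta_j$. The remainders in \eqref{grad} give $O(du\eta\mu)$, and replacing $\vt_+$ by $\vt$ costs $O(d^3\mu)$. Both are $O(d^3\Lambda)$. We conclude that
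\begin{equation}\label{work}
\frac{\sR^\circ:\nabla\vv_+}{\vt_+}+\frac{\vQ^\circ\cdot\nabla\vt_+}{\vt_+^2}=\sum_j\Gamma_j\Xi_j+O(d^3\Lambda),
\end{equation}
where
\[
\Gamma_j=\frac{\va_j\cdot\vc V_j+b_j\Theta_j}\vt,\qquad\Xi_j=\varpi_j\big[1+\zeta_j(\varpi_{j+1}-1)+\zeta_{j-1}(\varpi_{j-1}-1)\big],\qquad\av{\Xi_j}=1 .
\]

Near any point $(t,x)$, there are two possibilities. Either at most one $\Gamma_j$ is non--zero, or $\zeta_j=1$ for some $j$. In the latter case only $\Gamma_j$ and $\Gamma_{j+1}$ are present, and $\Xi_j=\Xi_{j+1}=\varpi_j\varpi_{j+1}$. In both cases, locally,
\begin{equation}\label{key}
\sum_i\Gamma_i\Xi_i=\Big\langle\sum_i\Gamma_i\Xi_i\Big\rangle\,\Xi_j\quad\mbox{for some }j .
\end{equation}
Thus the leading term of \eqref{work} is controlled by its mean. This is the central point of the construction.

\subsection{Momentum, energy and entropy balance}

We look for the new defects in the form
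\[
\sR_+=\sR^\circ+\sR'+\sR'',\qquad\vQ_+=\vQ^\circ+\vQ'+\vQ'',\qquad\bfphi_+=\bfphi'+\bfphi'' .
\]
The quantities $\sR',\vQ',\bfphi',k_+,\kappa_+$ are independent of $y$. They are determined from \eqref{aver} by the requirement $\av{\cJ(\cU_+)}=\cJ(\cU)$. Once a density and its flux are matched in this way, the corresponding component of \eqref{res} has zero mean. We then remove it, up to a negligible error, by the doubly primed term, which is $-\cA$ applied to that component. This does not affect the means already matched. In each of the three steps below, the residual is computed before the doubly primed term of that step is added.

\medskip\noindent\emph{Momentum.} By \eqref{mom} and $\av{f_if_j}=\delta_{ij}$,
\[
\sR'=\sR-\av{\vr_+\vw\otimes\vw},\qquad k_+=k-\tfrac12\av{\vr_+|\vw|^2},\qquad\kappa_+=\kappa-c_p\av{\vr_+\log(1-B)}
\]
are $O(d^2\eta)$. By \eqref{forc} and \eqref{divs}, $r_1^+=O(d^2\Lambda)$. Therefore $\sR''=O(d^2\eta)$, and with this term $r_1^+\approx0$. As $\sR^\circ$ and $\sR''$ are traceless, \eqref{trace} is preserved.

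\medskip\noindent\emph{Energy.} We have $c_p\av{\vr_+\vw(\vt_+-\vt)}=c_pp\sum_jb_j\va_j+O(d^2\eta)$. The other terms of $\Ov\vQ$ containing $\vw$ are $O(d^2\eta)$, so $\vQ'=O(d^2\eta)$ by \eqref{mom}. Next,
\begin{equation}\label{Lk}
L_+k_+,\ L_+\kappa_+,\ (\sR_+-\sR^\circ):\nabla\vv_+=O(d^2\eta\cdot dN)=O(d^3\Lambda),
\end{equation}
and $\sR^\circ:\nabla\vv_+=O(d^2\mu)$. Together with \eqref{forc} and \eqref{divs}, this gives $r_2^+=O(d^2\Lambda)$. Therefore $\vQ''=O(d^2\eta)$, and with this term $r_2^+\approx0$.

\medskip\noindent\emph{Entropy.} The profiles $\vt_+$ and $\sum\va_jf_j$ are even in $y$, while $\sR^\circ,\vQ^\circ$ are odd. Hence
\[
\av{\vQ^\circ(1/\vt-1/\vt_+)}=0,\qquad\av{\sR^\circ\vw}=O(du\eta\cdot d\eta)=O(d^3\eta).
\]
The other products of a defect and an oscillation in $\Ov\bfphi$ are $O(d^2\eta\cdot d)$. The mean $\av{f_if_jf_l}$ equals $3/4$ if $i=j=l$ and vanishes otherwise. So the last line of \eqref{aver} equals
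\[
\frac38\vr\sum_j\Big(\frac{|\va_j|^2}\vt+c_pb_j^2\Big)\va_j+O(d^3\eta).
\]
By \eqref{mom}, $\bfphi'=O(d^3\eta)$. We also have $(\vQ_+-\vQ^\circ)\cdot\nabla\vt_+=O(d^3\Lambda)$. With \eqref{out}, \eqref{work} and \eqref{Lk}, this yields
\[
r_3^+=\sum_j\Gamma_j\Xi_j+O(d^3\Lambda).
\]
The last component of \eqref{res} has zero mean and differs from $-r_3^+$ by a negligible term. Hence $\langle\sum\Gamma_j\Xi_j\rangle=O(d^3\Lambda)$. By \eqref{key}, $r_3^+=O(d^3\Lambda)$, and so $\bfphi''=O(d^3\eta)$.

\subsection{Proof of Proposition \ref{PI}}

We apply Lemma \ref{LA}(b) with $\cJ^0=\cJ(\cU)$ and evaluate. The result is a subsolution $\cU_+$ with source $\sigma$, and $U_+$ differs from the original $U$ by at most $Cd\le d/\ep$. By Lemma \ref{LG}(b), in the frame $[N,dN;\vv_+]$,
\[
\nabla U_+,\ D_+U_+=O(dN),\qquad\sR_+,\ k_+,\ \vQ_+,\ \kappa_+=O(du\eta),\qquad\bfphi_+=O(d^3\eta),
\]
with a constant depending on $C_0$. Passing to the frame $[\lambda_+,\nu_+;\vv_+]$ gains a factor $N/\lambda_+\le2\ep$ for each derivative. By \eqref{par},
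\[
dN\le2\ep\,\nu_+,\qquad du\eta\le\ep_+\cdot\ep_+^3d_+^2,\qquad d^3\eta\le\ep_+\cdot\ep_+^3d_+^3 .
\]
For large $\lambda$, these gains absorb the constant. Thus $\cU_+$ is of level $\lambda_+$ with constant $1$.

Every operation we used is either local in $(t,x)$ or the solution of a transport equation forward in time. This proves the claim about restrictions to $[0,t]$.

Finally, fix an integer $j>M_0+1$, so that $Z_j$ stays away from $t=0$. As $\tau$ is small, $H$ takes the value $j+1-2\delta_1$ at some point of $I\times\Omega$. At that point $B=b_jf_j$ and $|b_j|\ge cd$. Adding a suitable constant to $\Psi_j$ changes $f(\Psi_j)$ there by at least $1$, and it affects none of the estimates. This gives $\widetilde\cU_+$. \qed

\section{Proof of Theorem \ref{T1}}\label{P}

Let $\lambda_q=\lambda_0^{z^q}$, with $\lambda_0$ large. A subscript $q$ refers to the scales of $\lambda_q$ and to the $q$--th subsolution $\cU_q$. We construct $\cU_q$ of level $\lambda_q$ with constant $1$, with $U_q$ ranging in $\mathcal K$, and with sources $\sigma_q\to\sigma$.

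\subsection{The first subsolution}

The Lipschitz solution $\Ov U$ produces no entropy. We mollify its currents in $(t,x)$ at scale $l=\lambda_0^{-3/5}$, with a kernel that uses only later times. Let $U_0$ be determined by the mollification $V_l$ of $V=(\vr,\vm,E)$, and let $\cU_0$ be the state with these variables and the mollified currents. It is a subsolution with source $\sigma_0=0$.

In the frame $\{l\partial_t,l\partial_{x_i}\}$, we have $\nabla_{t,x}V_l=O(1)$. Moreover, $V(t',x')-V_l=O(l)$ within distance $Cl$ of any fixed point $(t',x')$. For analytic $\Phi$, the commutator $\Phi(V)_l-\Phi(V_l)$ is the integral of the kernel against the Taylor remainder
\[
\Phi(V(t',x'))-\Phi(V_l)-\Phi'(V_l)\big(V(t',x')-V_l\big)=O(l^2).
\]
Hence all defects are $O(l^2)$. Since $l^{-1}\ll\nu_0$ and $l^2\ll\lambda_0^{-1}\le\ep_0^3d_0^3$, the subsolution $\cU_0$ is of level $\lambda_0$ with constant $1$. Also, $\|U_0-\Ov U\|_{C^\alpha}\le Cl^{1-\alpha}$.

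\subsection{Approximation of the entropy production rate}

Let $\sigma=\varsigma\,\D h\,\D x\in\mathfrak S[\gamma,\delta_0]$, with $\delta_0\le1$. We use a one--sided version of the mollification along the flow from \cite{Is17}. Suppose $\cU_q$ is given. All estimates below are in the frame $[\lambda_q,\nu_q;\vv_q]$.

Let $\mathcal T_q(t,t')$ be the solution operator of $L_qg=0$ on scalars, and of $L_q\vc g=\vc g\cdot\nabla\vv_q$ on vector fields. It commutes with $\Div$. Fix $\psi\ge0$ supported in $[1/2,1]$ with integral $1$, and let $\tilde\psi(r)=\int_r^\infty\psi$. For a measure $F$ in time with values in functions of $x$, put
\[
M_qF(t)=\int_0^t\nu_q\psi(\nu_q(t-t'))\,\mathcal T_q(t,t')F(\D t'),\qquad
\widetilde M_qF(t)=\int_0^t\tilde\psi(\nu_q(t-t'))\,\mathcal T_q(t,t')F(\D t').
\]
In Lagrangian coordinates these are convolutions in time. Hence
\begin{equation}\label{MM}
L_q\widetilde M_qF=F-M_qF,\qquad M_qL_qg=L_qM_qg\quad\mbox{if }g(0,\cdot)=0 .
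\end{equation}
Lemma \ref{LG}(c), applied for each fixed $t'$, gives
\begin{equation}\label{Mest}
\begin{aligned}
F&=O_x(a)\,\D t&&\Rightarrow&M_qF&=O(a),&\widetilde M_qF&=O_x(a/\nu_q),\\
F&=O_x(a)\,\D h&&\Rightarrow&M_qF&=O(a\delta_0\nu_q^{1-\gamma}),&\widetilde M_qF&=O_x(a\delta_0\nu_q^{-\gamma}).
\end{aligned}
\end{equation}

Let $\mathsf J_q$ be the mollifier in $x$ at scale $1/\lambda_q$, let $\mathsf J_{-1}$ be the spatial mean, and let $\vv_{-1}=0$. Define
\[
\sigma_{q+1}=M_q\mathsf J_q\sigma,\qquad g_{q+1}=\widetilde M_q\mathsf J_q\sigma,\qquad g_0(t)=\int_0^t\mathsf J_{-1}\sigma(\D t').
\]
Then
\begin{equation}\label{gq}
\mathsf J_{q-1}\sigma-\sigma_q=L_{q-1}g_q\quad\mbox{for all }q\ge0 .
\end{equation}
We can write $(\mathsf J_q-\mathsf J_{q-1})\sigma=\Div\vc b_q$. For $q\ge1$, differentiating the mollifier with respect to its scale gives $\vc b_q=O_x(1/\lambda_{q-1})\,\D h$. For $q=0$, we take $\vc b_0=\mathsf J_0\nabla\Delta^{-1}(\sigma-\mathsf J_{-1}\sigma)=O_x(1)\,\D h$. By \eqref{MM} and \eqref{gq},
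\[
\sigma_{q+1}-\sigma_q=M_q(\mathsf J_q\sigma-\sigma_q)-(\sigma_q-M_q\sigma_q)=L_q\tilde\kappa+\Div\tilde\bfphi,
\]
where
\[
\tilde\kappa=M_qg_q-\widetilde M_q\sigma_q,\qquad\tilde\bfphi=M_q\big(\vc b_q+g_q(\vv_{q-1}-\vv_q)\big).
\]
Replacing $(\kappa_q,\bfphi_q)$ by $(\kappa_q-\tilde\kappa,\bfphi_q-\tilde\bfphi)$ therefore turns $\cU_q$ into a subsolution with source $\sigma_{q+1}$.

We check that this subsolution satisfies the hypotheses of Proposition \ref{PI}. The equation $r_3=0$ for $\cU_q$ and \eqref{level} give $\sigma_q=O(\ep_q^3d_q^2\nu_q)$. By \eqref{MM}, \eqref{Mest} and the last part of Lemma \ref{LG}(c), $\widetilde M_q\sigma_q=O(\ep_q^3d_q^2)$. For $q\ge1$ we have $g_q=O_x(\nu_{q-1}^{-\gamma})$. The bound $|\vv_q-\vv_{q-1}|\le u_q/\ep_{q-1}$ and the gradient estimates in \eqref{level} give $\vv_q-\vv_{q-1}=O_x(\nu_q/\lambda_{q-1})$. By \eqref{Mest} and the last condition in \eqref{par},
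\[
\tilde\kappa=O(\ep_q^3d_q^2),\qquad\tilde\bfphi=O\big(\nu_q\nu_{q-1}^{-\gamma}/\lambda_{q-1}\big)=O(\ep_q^3d_q^3),\qquad\sigma_{q+1}=O(\nu_q^{1-\gamma})=O(d_q^3\lambda_q).
\]
For $q=0$, all three quantities carry a factor $\delta_0$, so the same bounds hold if $\delta_0$ is small in terms of $\lambda_0$. The resulting constant $C_0$ does not depend on $q$, $\lambda_0$, or $\sigma$.

We fix first $\lambda_0$ and then $\delta_0$. Proposition \ref{PI} now yields $\cU_{q+1}$, with source $\sigma_{q+1}$.

\subsection{Passage to the limit}

We have $|U_{q+1}-U_q|\le d_q/\ep_q$ and $|\nabla_{t,x}(U_{q+1}-U_q)|\le Cd_q\lambda_{q+1}$. By interpolation,
\[
\|U_{q+1}-U_q\|_{C^\alpha(I\times\Omega)}\le C\lambda_q^{\iota-z(\beta-\alpha)}.
\]
The sum of these bounds is as small as we wish if $\lambda_0$ is large. Thus the $U_q$ stay in $\mathcal K$, and they converge in $C^\alpha$ to a limit $U[\sigma]$ with the required distance from the background. The defects tend to zero uniformly. By \eqref{gq}, $\sigma_q\to\sigma$ in the sense of distributions. Hence $U[\sigma]$ satisfies \eqref{E1}--\eqref{entro}.

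By induction, the restriction of $\cU_q$ to $[0,t]$ depends only on the restriction of $\sigma$ to $[0,t]$. The same is then true of $U[\sigma]$. Moreover, the corrections $\tilde\kappa,\tilde\bfphi$ at step $q$ vanish for $t\le1/(2\nu_q)$. So each $\cU_q$ is independent of $\sigma$ near $t=0$, and the initial value of $U[\sigma]$ does not depend on $\sigma$.

Finally, fix $q$, use $\widetilde\cU_+$ instead of $\cU_+$ at the $q$--th step, and continue the iteration. The limit $U^{(q)}$ obeys the same estimates, and it has the same initial data and the same production rate $\sigma$. By \eqref{par}, $\sum_{i>q}d_i/\ep_i\le2\ep_{q+1}^3d_q$. Therefore
\[
\tfrac12\ep_qd_q\le\sup|U^{(q)}-U[\sigma]|\le3d_q/\ep_q .
\]
These distances are positive and tend to zero, so infinitely many of the $U^{(q)}$ are distinct. Theorem \ref{T1} is proved. \qed

\section{Conclusion}\label{C}

For H\"older continuous flows of a perfect gas on the 3--D torus, we arrive at the following picture:
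\begin{itemize}
\item above the exponent $1/3$, no entropy is produced \cite{DE};
\item below $1/3$, any bounded non--negative production rate occurs, and the total entropy of a $C^\alpha$ solution has, in general, no better H\"older exponent than $2\alpha/(1-\alpha)$, see Theorem \ref{T2};
\item near any smooth state there are data for which all small production rates occur, each of them infinitely many times, see Theorem \ref{T1}.
\end{itemize}
For these data, a criterion that depends only on $\sigma$ cannot select a unique solution with a production rate in $\mathfrak S[\gamma,\delta_0]$, even if it is restricted to $C^\alpha$ flows. A solution maximal in the sense of Dafermos, if there is one, cannot start with a finite rate.

Our argument does not cover the endpoint exponents. It does not cover the 2--D case either, because the exchange in Section \ref{cell} needs a velocity orthogonal to two independent wave vectors.

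\end{document}
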